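\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Ax}{\mathsf{T}}
\newcommand{\Abs}{\operatorname{Abs}}

\begin{document}

\title{Finite Determination and Decidability for Curve Complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $R$ be a compact, connected surface, orientable or not. We prove that edge-preserving maps into the curve complex of $R$ are finitely determined: every finite set $F$ in an arbitrary graph $Y$ lies in a finite set $F'$ such that a map on $F$ extends to $Y$ as soon as it extends to $F'$. We also prove that the first-order theory of the curve complex is decidable. In particular, an algorithm recognizes its finite rigid and superrigid sets. Both theorems hold as well for arc graphs, pants graphs, and all other graphs of systems of disjoint curves and arcs with finitely many orbits of edges.
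\end{abstract}

{\small Key words: Curve complex, mapping class group, finite rigidity, decidability}

\section{Introduction}

Let $R$ be a compact, connected surface, possibly nonorientable and possibly with boundary, and let $Mod_R$ be its group of self-homeomorphisms modulo isotopy. By a \emph{curve} we mean the isotopy class of a simple closed curve that is not boundary parallel and bounds neither a disk nor a M\"obius band. The simplices of the \emph{curve complex} $\C(R)$ are the sets of pairwise disjoint curves. A simplicial map from a subcomplex to $\C(R)$ is \emph{superinjective} if pairs with nonzero geometric intersection number go to such pairs. The subcomplex is \emph{rigid}, respectively \emph{superrigid}, if each of its locally injective, respectively superinjective, simplicial maps to $\C(R)$ is the restriction of a mapping class. A map of graphs is \emph{edge-preserving} if it takes edges to edges. We identify a set of vertices with the subgraph that it spans.

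Finite rigid sets have been found by explicit constructions, one complex at a time. This leaves two questions. Is there a general reason why a finite part of a locally infinite complex should control its maps? And which finite sets are rigid? We treat both questions for a large class of complexes.

A \emph{system} is a nonempty collection of pairwise disjoint, nonisotopic curves and essential arcs, together with a possibly empty set of its complementary components, all up to isotopy. The set $V$ of systems consists of finitely many $Mod_R$-orbits. A \emph{geometric graph} on $R$ is a graph whose vertex set is an invariant subset of $V$ and whose edge set is a finite union of orbits. Examples are the graphs of all curves, of separating, nonseparating or two-sided curves, the arc, flip, pants and Hatcher--Thurston graphs, and the 1-skeleta of the complexes of regions of \cite{BM}. There are two main results.

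\begin{theorem}\label{main1}
Let $X$ be a geometric graph on $R$, let $Y$ be any graph, and let $F\subset Y$ be finite. There is a finite set $F'$ with $F\subset F'\subset Y$ such that every edge-preserving map $F'\to X$ agrees on $F$ with an edge-preserving map $Y\to X$.
\end{theorem}

For instance, $Y$ can be the curve graph of any other surface, with no condition on its complexity. The case $F=\emptyset$ says that $Y$ maps to $X$ if all its finite subgraphs do.

A \emph{first-order statement about systems} is built, by Boolean connectives and quantifiers over $V$, from equalities and from conditions of the form ``$(x_1,\dots,x_k)$ is in the $Mod_R$-orbit of $(v_1,\dots,v_k)$'', where the $v_i$ are given systems. Given systems may also appear as constants. Every first-order statement about a geometric graph can be written in this way.

\begin{theorem}\label{main2}
For each $R$ there is an algorithm that decides whether a first-order statement about systems on $R$ is true. In particular, $\C(R)$ and all geometric graphs on $R$ have decidable first-order theories.
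\end{theorem}

The first theorem converts global rigidity into finite rigidity. The \emph{rigid expansion} of a finite set $Z\subset X$ is the finite set obtained by adding every vertex that is the only common neighbor of some subset of $Z$. A \emph{seed} is a finite set whose iterated rigid expansions exhaust $X$.

\begin{corollary}\label{cor1}
Let $X$ be a geometric graph whose edge-preserving self-maps are all induced by homeomorphisms. Then every finite $F\subset X$ lies in a finite $F'$ such that each edge-preserving map $F'\to X$ agrees on $F$ with a homeomorphism. If $X$ also has a seed, then $X$ is an increasing union of finite sets $Z_j$ such that every edge-preserving map $Z_j\to X$ is induced by a homeomorphism.
\end{corollary}

The second theorem answers the second question algorithmically.

\begin{corollary}\label{cor2}
For each $R$ there are algorithms that decide whether a finite subcomplex of $\C(R)$ is rigid and whether it is superrigid. There is also an algorithm that, given $k$, lists up to homeomorphism all superrigid subcomplexes spanned by $k$ curves.
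\end{corollary}

On orientable surfaces the subject begins with the theorem of Ivanov \cite{Iv}, Korkmaz \cite{K1} and Luo \cite{L} that, with a few exceptions, automorphisms of $\C(R)$ come from homeomorphisms. Irmak \cite{Ir1} introduced superinjective maps and extended the theorem to them. Aramayona--Leininger \cite{AL1,AL2} constructed finite rigid sets and exhaustions by them. Analogues were then constructed for pants graphs \cite{HLM}, arc complexes \cite{Sh} and nonseparating curve complexes \cite{dP}. In genus at least three, Hern\'andez Hern\'andez proved that every edge-preserving self-map of the curve graph comes from a homeomorphism \cite{H1} and that this graph has a seed \cite{H2}, so both parts of Corollary \ref{cor1} apply to it.

Questions about the first-order theory were raised by Bering--Conant--Gaster \cite{BCG}. Aougab--Biringer--Gaster \cite{ABG} gave an algorithm that decides whether a finite graph is an induced subgraph of the curve graph of an orientable surface. This settles the existential sentences in the language of graphs. Disarlo--Koberda--de la Nuez Gonz\'alez \cite{DKN} proved $\omega$-stability and a relative quantifier elimination for these graphs, and Mohammadi Khangheshlaghi--Tent \cite{MT} axiomatized the Farey graph. To our knowledge, no decision procedure for the full theory was known beyond such low complexity cases.

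On nonorientable surfaces, Atalan--Korkmaz \cite{AK} determined the automorphisms of $\C(R)$ outside some small cases, Ilbira--Korkmaz \cite{IK} found finite rigid sets, and Irmak \cite{Ir2} exhausted $\C(R)$ by finite superrigid sets. The last two papers exclude the surfaces of genus $g$ with $4-g$ boundary components. Hern\'andez Hern\'andez--Hidber \cite{HH} recently found seeds for closed surfaces of genus at least six. The present work started from \cite{Ir2}, and it excludes no surface.

Both theorems come from a normal form in nonstandard extensions of $Mod_R$ (Theorem \ref{nf}). The idea of studying such extensions through words in generic elements of subsurface groups is due to \cite{DKN}, following the work of Baudisch--Martin-Pizarro--Ziegler \cite{BMZ} on right-angled buildings. We also use Behrstock's inequality \cite{B} and a ping-pong argument in the style of Clay--Leininger--Mangahas \cite{CLM}. Our normal form lets a subsurface absorb smaller ones on one side only, and this makes its letters unique. They can then be relabeled freely, which gives Theorem \ref{main2}. They can also be replaced by ordinary mapping classes, which gives Theorem \ref{main1} and a finite parametrization of all maps from a finite graph (Theorem \ref{param}). We obtain no bound on the size of $F'$ or on the running time of the algorithms.

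\section{Surfaces with $\chi(R)\geq 0$}

If $\chi(R)\ge 0$ and $R$ is not the torus, then $V$ is finite and Theorem \ref{main2} is trivial. By compactness of $X^Y$, a map $F\to X$ with no edge-preserving extension to $Y$ has none to some finite set containing $F$. There are finitely many maps $F\to X$, so Theorem \ref{main1} follows.

Capping the boundary of a one-holed torus identifies its mapping class group with that of the torus, and its systems without arcs with the systems on the torus. So the theorems for the torus follow from those for the one-holed torus. From now on $\chi(R)<0$.

\section{Subsurfaces and projections when $\chi(R)<0$}

We collect the geometric facts that we need. They are versions of familiar ones, and we prove them in order to include nonorientable surfaces. For the basic facts about isotopies see \cite{E}.

Write $G=Mod_R$. This group is finitely generated; see \cite{K2} for the nonorientable case. Replace $R$ by its interior, with a complete hyperbolic metric of finite area. Curves are now simple closed geodesics.

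A \emph{domain} is either a two-sided curve, called an \emph{annular} domain, or a component of the complement of a possibly empty set of disjoint curves, called an \emph{open} domain. The group $G$ acts on the set $\D$ of domains with finitely many orbits. If $D$ is open, $\partial D$ is the set of curves in its frontier, and $G_D$ consists of the classes of homeomorphisms supported in $D$. Thus $G_R=G$. If $D=a$ is annular, then $\partial D=\{a\}$ and $G_D$ is generated by a Dehn twist $t_a$. We write
\begin{itemize}
\item $E\le D$ if $E\subset D$ or $E\in\partial D$;
\item $E\perp D$ if $E\cap D=\emptyset$ and $E,D$ are incomparable under $\le$;
\item $E\pitchfork D$ if $E\cap D\neq\emptyset$ and $E,D$ are incomparable;
\item $E\prec D$ if $E<D$ or $E\perp D$.
\end{itemize}
Note that a two-sided boundary curve of an open domain is below that domain, and is not orthogonal to it. The relation $\le$ is a partial order whose chains have bounded length. The \emph{height} of $D$ is the greatest length of a chain ending at $D$.

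\begin{lemma}\label{order}
(i) If $E\le D$ then $G_E\subset G_D$. If $E\perp D$ then $G_E$ and $G_D$ commute. If $E\prec D$ or $E=D$, then $G_E$ fixes $D$.

(ii) If $E'\le E\prec D$ then $E'\prec D$.
\end{lemma}

\begin{proof}
Part (i) follows by looking at supports. Part (ii) is clear if $E<D$. If $E\perp D$, then $D$ misses the closure of $E$, and hence the closure of $E'$. So $E'\cap D=\emptyset$ and $D\not\le E'$, which gives $E'\prec D$.
\end{proof}

\begin{lemma}\label{stab}
Let $D$ be an open domain, and let $\sigma$ be a system on the surface $D$, with arcs ending on $\partial D$ or in cusps. The stabilizer of $\sigma$ in $G_D$ has the form $G_{E_1}\cdots G_{E_k}\Phi$, where each $E_i<D$ and $\Phi$ is a finite set containing $1$.
\end{lemma}

\begin{proof}
Let $P\subset G_D$ be generated by the twists about the two-sided curves of $\partial D$ and by the homeomorphisms supported in $D$ that are the identity near $\sigma$. Then $P$ stabilizes $\sigma$. Conversely, the elements of the stabilizer that preserve each member of $\sigma$, its orientation, and its sides if it has two, form a subgroup of finite index. Each of them can be made the identity near $\sigma$ by an isotopy of $D$. This isotopy may rotate the boundary circles of $D$, which changes the class in $G$ only by boundary twists. So $P$ has finite index in the stabilizer.

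The group $P$ is the product of the boundary twist groups and the groups supported on the components of the complement in $D$ of a regular neighborhood of $\sigma\cup\partial D$. These groups commute, and the components are incompressible. A component of negative Euler characteristic straightens to an open domain $E<D$ and contributes $G_E$. An annulus about a two-sided curve $a$ contributes $G_a$, and $a<D$. The remaining components are disks, once-punctured disks, M\"obius bands, and annuli around cusps or M\"obius bands. They contribute trivial groups.
\end{proof}

Fix a set $\D_0$ of orbit representatives in $\D$, and a finite symmetric generating set $S\ni1$ of $G$. Each curve of a pants decomposition has a \emph{dual} curve, which crosses it and misses the others. Hence there is a finite set $\mu$ of curves such that every curve crosses a member of $\mu$. Enlarge $\mu$ so that it contains $\partial D$ for all $D\in\D_0$. Let $m_0\ge3$ bound the number of crossings between any two curves of $\mu\cup s\mu$, for all $s\in S$, and put $M=2m_0+3$.

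For $D\ne R$ we define a graph $\A(D)$ and projections $\pi_D$, following Masur--Minsky \cite{MM}. If $D$ is open, the vertices are the curves in $D$ and the isotopy classes of essential arcs in $D$ with ends on $\partial D$. For a curve $\gamma$, the set $\pi_D(\gamma)$ consists of the components of $\gamma\cap D$. If $D=a$ is annular, the vertices are the complete geodesics that cross the core of the annular cover of $R$ associated to $a$, and $\pi_a(\gamma)$ consists of the lifts of $\gamma$ among them. In both cases distinct vertices are adjacent if they cross at most $M$ times in minimal position.

These graphs and projections are $G$-equivariant, the action in the annular case being defined through the circle at infinity. Each orbit map $k\mapsto t_a^ku$ is a quasi-isometry $\mathbb Z\to\A(a)$ \cite[\S2.4]{MM}. Orientability of $R$ plays no role in this fact: the winding number of a geodesic about the annulus is a quasi-isometry to $\mathbb R$, and $t_a^k$ changes it by $\pm k$ up to a bounded error.

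The set $\pi_D(x\mu)$ is nonempty for each $x\in G$, since a curve of $x\mu$ crosses $\partial D$. Let $d_D(x,y)$ be the Hausdorff distance between $\pi_D(x\mu)$ and $\pi_D(y\mu)$. For $D=R$, let $d_R$ be the left-invariant word metric given by $S$ and the groups $G_E$ with $E\in\D_0\setminus\{R\}$. In all cases $d_{zD}(zx,zy)=d_D(x,y)$.

\begin{lemma}\label{lifts}
Let $\tilde a\subset\mathbb H^2$ be a lift of a two-sided curve $a$, with stabilizer $\langle\tau\rangle$.

(i) If a geodesic $\ell$ crosses $\tilde a$, then each other lift $\tilde a'$ of $a$ is crossed by at most one translate $\tau^k\ell$.

(ii) Let $\tilde\beta,\tilde\gamma$ be lifts of curves $\beta,\gamma$, both crossing $\tilde a$. If $\tilde\gamma$ crosses $m$ translates $\tau^k\tilde\beta$, then $\gamma$ has a segment that misses $a$ and crosses $\beta$ at least $(m-3)/2$ times.
\end{lemma}

\begin{proof}
(i) Otherwise $\ell$ crosses $\tilde a$ and two translates of $\tilde a'$. These two lie on the same side of $\tilde a$ and at the same distance from it. So none of the three disjoint geodesics separates the other two, and $\ell$ cannot cross them all.

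(ii) At least $(m-1)/2$ of the crossings lie on one side of $\tilde a$. Order them along $\tilde\gamma$, starting from $\tilde a$. If another lift of $a$ met this ray at or before the next to last crossing, it would be crossed by the last two translates of $\tilde\beta$, contrary to (i). So the segment from the first to the next to last crossing misses all lifts of $a$. It projects injectively to $\gamma$, because $\gamma$ crosses $a$.
\end{proof}

Part (ii) of the next lemma is Behrstock's inequality. We follow Leininger's proof, recorded in \cite{Ma}.

\begin{lemma}\label{behr}
(i) $d_D(1,s)\le1$ for all $D\in\D$ and $s\in S$.

(ii) Let $x,y,z\in G$, $D\in x\D_0$ and $E\in y\D_0$. If $D\pitchfork E$, then $d_D(y,z)\le2$ or $d_E(x,z)\le2$.
\end{lemma}

\begin{proof}
(i) This is clear for $D=R$. Otherwise $\pi_D(\mu)\cup\pi_D(s\mu)$ has diameter at most $1$, by the choice of $M$ and Lemma \ref{lifts}(ii). In particular $d_D$ is finite, and each $\pi_D(x\mu)$ has diameter at most $1$.

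(ii) Neither domain is $R$. The sets $\pi_D(\partial E)\subset\pi_D(y\mu)$ and $\pi_E(\partial D)\subset\pi_E(x\mu)$ are nonempty. Suppose $d_D(y,z)\ge3$, and choose $\gamma\in z\mu$ with $\pi_D(\gamma)\neq\emptyset$. A vertex of $\pi_D(\gamma)$ and a vertex of $\pi_D(\partial E)$ are at distance at least $2$, so they cross more than $M$ times. Hence $\gamma$ has a segment $I$ that misses $\partial D$ and contains three consecutive crossings $p_-,p,p_+$ with $\partial E$. For annular $D$ this uses Lemma \ref{lifts}(ii).

If $E$ is open, one of the segments $(p_-,p)$, $(p,p_+)$ is a component of $\gamma\cap E$. It misses $\partial D$, so $d_E(x,z)\le2$.

If $E=b$ is annular, lift $I$ to $\tilde I\subset\tilde\gamma$, with the three crossings on lifts $\tilde b_-,\tilde b,\tilde b_+$ of $b$. Let $\ell$ be a lift of a curve of $\partial D$ that crosses $\tilde b$. The translates of $\ell$ by the stabilizer of $\tilde b$ miss $\tilde I$. So any of them that crosses $\tilde\gamma$ also crosses $\tilde b_-$ or $\tilde b_+$. By Lemma \ref{lifts}(i) there are at most two of these, and again $d_E(x,z)\le2$.
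\end{proof}

\begin{lemma}\label{bounded}
There is an integer $K$ with the following properties.

(i) If $E\in\D_0$, $E\prec D$ and $h\in G_E$, then $d_D(1,h)\le K$.

(ii) For each $D\in\D_0$ there is a set $B_D\subset G_D$, the union of a finite set and finitely many groups $G_E$ with $E<D$, such that every $h\in G_D$ with $d_D(1,h)\le r$ is a product of at most $K(r+1)$ elements of $B_D$.
\end{lemma}

\begin{proof}
For $D=R$ both parts hold by definition.

Let $D=a$ be annular. Part (ii) holds with $B_D=\{t_a^{\pm1}\}$, since the orbit maps are quasi-isometries. In (i) we have $E\perp a$. Extend $\partial E\cup\{a\}$ to a pants decomposition, and let $\gamma$ be dual to $a$. Then $h$ has a representative that is the identity on $a\cup\gamma$, so it fixes a vertex of $\A(a)$. It commutes with $t_a$, so it fixes a whole $\langle t_a\rangle$-orbit. These orbits are coarsely dense, with a uniform constant because there are finitely many $G$-orbits of curves. This gives (i).

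Let $D\neq R$ be open. If $E\cap D=\emptyset$ in (i), then $h$ acts trivially on $\A(D)$. Otherwise $E\subsetneq D$, and $D$ contains a curve of $\partial E$. This curve lies in $\mu\cap h\mu$, so $d_D(1,h)\le1$.

For (ii), note that $G_D$ induces a finite index subgroup of the mapping class group of $D$. Up to homeomorphism there are finitely many pairs of curves or arcs with at most $M$ crossings, so $G_D$ has finitely many orbits of vertices and edges in $\A(D)$. Choose vertex representatives $u_1,\dots,u_p$ with $u_1\in\pi_D(\mu)$. Choose a finite set $\Psi\subset G_D$ such that every oriented edge is equivalent to some $(u_i,\psi u_j)$ with $\psi\in\Psi$. A path of length $l\le r+1$ from $u_1$ to $hu_1$ gives $h=s_0\psi_1s_1\cdots\psi_ls_l$, where $\psi_j\in\Psi$ and each $s_j$ stabilizes some $u_i$. Now apply Lemma \ref{stab} to these $p$ stabilizers.
\end{proof}

\section{A normal form in extensions of $Mod_R$}

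Consider the first-order structure with three sorts $G,\D,V$. Its language has the group operations, the two actions, the relations $\le$, $\perp$ and $h\in G_D$, a relation $d_D(x,y)\le r$ for each integer $r\ge0$, and constants for all elements. Fix a set $V_0$ of orbit representatives in $V$. Let $\Ax$ be the following set of sentences, all true in this structure.
\begin{itemize}
\item[(T1)] $G$ is a group acting on $\D$ and $V$ and preserving $\le$ and $\perp$. Each $G_D$ is a subgroup, $xG_Dx^{-1}=G_{xD}$, and $G_R=G$. Each $d_D$ satisfies the pseudometric inequalities, and $d_{zD}(zx,zy)=d_D(x,y)$. The statements about $d_D$ are schemes indexed by integers.
\item[(T2)] The true atomic and negated atomic sentences in the relations $=$, $\le$, $\perp$, and the true sentences $g\in G_D$.
\item[(T3)] Lemmas \ref{order}(i), \ref{behr} and \ref{bounded}, for a fixed choice of $K$ and the sets $B_D$. Lemma \ref{bounded}(ii) gives one sentence for each $D\in\D_0$ and each $r$.
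\item[(T4)] Every system is in the orbit of exactly one $v_0\in V_0$. The stabilizer of $v_0$ equals a fixed product $G_{E_1}\cdots G_{E_k}\Phi$ given by Lemma \ref{stab}.
\item[(T5)] For $D\in\D_0$ with $d_D$ bounded on $G_D$, a sentence stating a bound. For the other $D\in\D_0$ and each $r$, the sentence that $G_D$ has $r$ elements at pairwise $d_D$-distance greater than $r$.
\end{itemize}
For $v\in V$ in the orbit of $v_0\in V_0$, let $\D_v$ be the set of domains $D$ such that $D\le gE_i$ for some $i$ and some $g\in G$ with $gv_0=v$. It is closed downward and invariant under the stabilizer of $v$.

In this section we fix an arbitrary model of $\Ax$. Denote its group by $\Gamma$, its set of systems by $W$, and its subsurface groups by $\Gamma_D$. By (T2) we have $G\subset\Gamma$, $V\subset W$ and $G_D\subset\Gamma_D$. The word ``domain'' will still mean an element of $\D$, although the axioms also hold for the new elements of that sort. By (T3) and (T4), $\Gamma_D$ fixes $v$ whenever $D\in\D_v$.

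For $x,y\in\Gamma$ write $x\approx_Dy$ if $d_D(x,y)\le r$ for some integer $r$. This equivalence relation is invariant under left multiplication by elements that fix $D$. So
\[\Gamma_D^0=\{h\in\Gamma_D: h\approx_D1\}\]
is a subgroup of $\Gamma_D$, and its left cosets are the $\approx_D$-classes in $\Gamma_D$.

\begin{lemma}\label{approx}
Let $x\in\Gamma$.

(i) $xg\approx_Dx$ for all $g\in G$.

(ii) If $E\prec D$, $h\in\Gamma_E$ and $x\approx_D1$, then $hx\approx_D1$.

(iii) If $D\pitchfork E$, then $x\approx_D1$ or $x\approx_E1$.

(iv) $\Gamma^0_D$ is generated by $G_D$ and the groups $\Gamma_E$ with $E<D$.
\end{lemma}

\begin{proof}
Part (i) follows from $d_D(x,xs)=d_{x^{-1}D}(1,s)\le1$ for $s\in S$. For (ii), choose $g\in G$ with $E\in g\D_0$. Lemma \ref{bounded}(i) gives $d_D(g,hg)\le K$, so $h\approx_D1$ by (i). Since $h$ fixes $D$, we also have $hx\approx_Dh$. Part (iii) follows from (i) and Lemma \ref{behr}(ii).

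In (iv), the listed groups lie in $\Gamma_D^0$ by (i) and (ii). By (i) we have $g\Gamma_D^0g^{-1}=\Gamma^0_{gD}$ for $g\in G$. So for the reverse inclusion we may assume $D\in\D_0$, and use Lemma \ref{bounded}(ii).
\end{proof}

A \emph{letter} is a pair $(D,h)$ with $h\in\Gamma_D\setminus\Gamma_D^0$. A \emph{word} $w$ is a finite sequence of letters, and $[w]\in\Gamma$ is the product of its group elements. Define the set of domains \emph{absorbed} by a word by $\Abs(\emptyset)=\emptyset$ and
\[
\Abs\big((E,h)w\big)=\{D: D\le E\}\ \cup\ \{D\in\Abs(w): D\perp E\}.
\]
The empty word is \emph{normal}, and $(E,h)w$ is normal if $w$ is normal and $E\notin\Abs(w)$. These notions depend only on the sequence of domains. A \emph{swap} interchanges adjacent letters with orthogonal domains. We write $w\sim w'$ if the two words differ by swaps.

\begin{lemma}\label{words}
(i) $\Abs(w)$ is closed downward.

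(ii) Swaps preserve $[w]$, $\Abs(w)$ and normality.

(iii) $D\in\Abs(w)$ if and only if $w=p\,(E,h)\,q$, where $D\le E$ and $D$ is orthogonal to every domain of $p$. In that case $k[w]=[p]\,kh\,[q]$ for all $k\in\Gamma_D$. If $D<E$, then $(E,kh)$ is a letter. If $D=E$, then $w\sim(E,h)pq$.

(iv) An initial segment of a normal word is normal.

(v) If $(E,h)w$ is normal and $E\prec D$, then $D\in\Abs((E,h)w)$ if and only if $D\in\Abs(w)$.
\end{lemma}

\begin{proof}
Part (i) follows by induction from Lemma \ref{order}(ii). By the same lemma, if $E\perp E'$ then
\[
\Abs\big((E,h)(E',h')w\big)=\{D\le E\}\cup\{D\le E'\}\cup\{D\in\Abs(w):D\perp E,\ D\perp E'\}.
\]
This word is normal exactly when $w$ is normal and $E,E'\notin\Abs(w)$. Both descriptions are symmetric in the two letters, and $h,h'$ commute. This proves (ii).

Part (iii) follows by unwinding the definition, using $\Gamma_D\subset\Gamma_E^0$ for $D<E$. It shows that $\Abs(q)\subset\Abs(qu)$ for all words $q,u$, which gives (iv). Part (v) is immediate if $E\perp D$. If $E<D$, then $D$ is not in the first set by definition, and it is not in the second by (i).
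\end{proof}

\begin{lemma}\label{ping}
If $w$ is normal and $D\notin\Abs(w)$, then $[w]\approx_D1$. Consequently, if $(D,h)w$ is normal, then $h[w]\approx_Dh\not\approx_D1$.
\end{lemma}

\begin{proof}
We induct on the length, the empty word being trivial. Let $w=(E,k)w_1$. Then $D\not\le E$, so $E\prec D$ or $E\pitchfork D$. In the first case $D\notin\Abs(w_1)$ by Lemma \ref{words}(v). So $[w_1]\approx_D1$, and Lemma \ref{approx}(ii) applies. In the second case we use $E\notin\Abs(w_1)$ to get $[w_1]\approx_E1$. Then $[w]\approx_Ek\not\approx_E1$, and Lemma \ref{approx}(iii) applies.
\end{proof}

\begin{lemma}\label{mult}
Let $w$ be normal and $k\in\Gamma_E$. There is a normal word $w'$ with $[w']G=k[w]G$ such that
\[D\in\Abs(w')\iff D\in\Abs(w)\]
whenever $E\prec D$. If $k\in\Gamma_E^0$, this can be arranged for $D=E$ as well.
\end{lemma}

\begin{proof}
We induct on the height of $E$. First let $k\in\Gamma_E^0$. By Lemma \ref{approx}(iv) it suffices to multiply by one generator at a time. For $g\in G_E$, replace each letter $(U,h)$ of $w$ by $(gU,ghg^{-1})$. The new word is normal and absorbs $g\Abs(w)$, and $g$ fixes all the domains $D$ in question. For an element of $\Gamma_{E'}$ with $E'<E$, use the induction hypothesis. It applies because $E'\prec D$ for all these $D$, by Lemma \ref{order}(ii).

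Now let $k\notin\Gamma_E^0$. If $E\notin\Abs(w)$, take $w'=(E,k)w$ and use Lemma \ref{words}(v). Otherwise write $w=p(U,h)q$ with $E\le U$ as in Lemma \ref{words}(iii). If $(U,kh)$ is a letter, take $w'=p(U,kh)q$. If not, then $U=E$, $kh\in\Gamma_E^0$ and $w\sim(E,h)pq$. Apply the first case to $kh$ and the normal word $pq$, and use Lemma \ref{words}(v) again.
\end{proof}

\begin{lemma}\label{first}
Let $w,w'$ be normal words with $[w]G=[w']G$. Then $\Abs(w)=\Abs(w')$. If $w$ is empty, so is $w'$. If $w=(D,h)w_1$, then $w'\sim(D,h')w_1'$ with $h^{-1}h'\in\Gamma_D^0$.
\end{lemma}

\begin{proof}
We induct on the length of $w$, for all $w'$ at once. If $w$ is empty, then $[w']\in G$, so $w'$ is empty by Lemmas \ref{ping} and \ref{approx}(i).

Let $w=(D,h)w_1$. Then $[w']\approx_D[w]\approx_Dh\not\approx_D1$, so $D\in\Abs(w')$ by Lemma \ref{ping}. Write $w'=p(E,h')q$ as in Lemma \ref{words}(iii).

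Suppose $D<E$. The word $p(E,h^{-1}h')q$ has the same domains as $w'$, so it is normal and absorbs $D$. It represents the coset $[w_1]G$. By induction $D\in\Abs(w_1)$, contradicting the normality of $w$.

Hence $D=E$ and $w'\sim(D,h')w_1'$, where $w_1'=pq$. Lemma \ref{ping} gives $h'\approx_D[w']\approx_Dh$, so $k=h^{-1}h'$ lies in $\Gamma_D^0$. Now $[w_1]G=k[w_1']G$. By Lemma \ref{mult} and induction, $w_1$ and $w_1'$ absorb the same domains among those orthogonal to $D$. Therefore $\Abs(w)=\Abs(w')$.
\end{proof}

For each domain $D$ choose a set $T_D$ of representatives for the nontrivial left cosets of $\Gamma_D^0$ in $\Gamma_D$. No compatibility between these choices is needed. A letter $(D,t)$ is \emph{basic} if $t\in T_D$, and a \emph{basic word} is a normal word in basic letters.

\begin{theorem}\label{nf}
Every $x\in\Gamma$ can be written as $x=[w]g$ with $w$ a basic word and $g\in G$. The element $g$ is unique, and $w$ is unique up to swaps. If $x$ fixes $v\in V$, then $g$ fixes $v$ and all domains of $w$ lie in $\D_v$.
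\end{theorem}

\begin{proof}
Uniqueness follows from Lemma \ref{first} by cancelling first letters one at a time.

For existence, let $(\mathcal E,H)$ be $(\D,G)$ or $(\D_v,\operatorname{Stab}_G(v))$. In both cases $\mathcal E$ is closed downward and $H$-invariant, and $H$ contains $G_D$ for all $D\in\mathcal E$. Consider expressions
\[x=h_1\cdots h_m\,g,\qquad h_i\in\Gamma_{D_i},\quad D_i\in\mathcal E,\quad g\in H.\]
In the first case every $x$ has one, since $\Gamma=\Gamma_R$. In the second case every $x$ fixing $v$ has one, by (T4). We show that such an $x$ has an expression given by a basic word.

The \emph{weight} of an expression is the list of the numbers of $D_i$ of each height, starting with the greatest possible height. Weights are well ordered lexicographically. We induct on the least weight of an expression for $x$, and we take an expression of that weight. If $m=0$ there is nothing to prove.

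A factor in $\Gamma^0_{D_i}$ can be replaced by factors of smaller height and elements of $G_{D_i}$, by Lemma \ref{approx}(iv). The latter can be moved to the right by conjugation, which preserves heights and $\mathcal E$. This lowers the weight, so every $(D_i,h_i)$ is a letter. These letters form a normal word, since otherwise Lemma \ref{words}(iii) would merge two factors.

Write $h_1=tk$ with $t\in T_{D_1}$ and $k\in\Gamma^0_{D_1}$. By the same replacement, $t^{-1}x=kh_2\cdots h_mg$ has an expression of smaller weight. So $t^{-1}x=[w_1]g'$, where $w_1$ is basic with domains in $\mathcal E$, and $g'\in H$. The word $(D_2,h_2)\cdots(D_m,h_m)$ does not absorb $D_1$. By the last sentence of Lemma \ref{mult} and by Lemma \ref{first}, neither does $w_1$. Hence $(D_1,t)w_1$ is the required basic word.
\end{proof}

\begin{theorem}\label{vertices}
Every element of $W$ has the form $[w]v$ with $w$ a basic word and $v\in V$. Two such elements $[w]v$ and $[w']v'$ are equal if and only if $v=v'$ and
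\[w\sim w_0u,\qquad w'\sim w_0u'\]
for some words $w_0,u,u'$, where all domains of $u$ and $u'$ lie in $\D_v$. The $\Gamma$-orbit of $(v_1,\dots,v_k)\in V^k$ consists of the tuples $([w]gv_1,\dots,[w]gv_k)$ with $w$ basic and $g\in G$.
\end{theorem}

\begin{proof}
The first and last statements follow from (T4) and Theorem \ref{nf}. The stated condition is clearly sufficient for equality.

Suppose $[w]v=[w']v'$. Write $w\sim w_0u$, where $u$ has its domains in $\D_v$ and is as long as possible. Write $w'\sim w_0'u'$ in the same way for $v'$. Then $w_0,w_0'$ are basic and $[w_0]v=[w_0']v'$. By (T4), $v'=gv$ for some $g\in G$. The element $[w_0]^{-1}[w_0']g$ fixes $v$. So it equals $[z]g'$, where $z$ is basic with domains in $\D_v$, and $g'\in G$ fixes $v$.

The word $w_0z$ is normal. Otherwise $w_0=p(D,t)q$ with $D\in\Abs(qz)\setminus\Abs(q)$. By Lemma \ref{words}(iii), $D$ is then orthogonal to all domains of $q$, and $D\le E$ for a domain $E$ of $z$. So $D\in\D_v$ and $(D,t)$ can be swapped to the end of $w_0$, contrary to the choice of $u$.

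Since $[w_0']g=[w_0z]g'$, uniqueness gives $g=g'$ and $w_0'\sim w_0z$. Thus $v'=v$, and $z$ is empty by the choice of $u'$.
\end{proof}

\section{Finite determination of edge-preserving maps}

In this section the model of $\Ax$ is an ultrapower of $(G,\D,V)$, for an ultrafilter on a set $I$. ``Almost all'' refers to this ultrafilter. Let $X$ be a geometric graph and let $X^*$ be its ultrapower. Since $X$ has finitely many orbits of vertices and edges, the vertices and edges of $X^*$ are the $\Gamma$-translates of those of $X$.

We construct retractions $X^*\to X$. The link between such retractions and compactness for systems of equations is classical \cite{W}. We need more than one retraction: they must recover the coordinates of each point.

A \emph{substitution} $e$ assigns to each basic letter $(D,t)$ an element of $G_D$. For a basic word $w$, let $e(w)\in G$ be the corresponding product.

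\begin{lemma}\label{retract}
For each substitution $e$, the formula $\rho_e([w]v)=e(w)v$ defines an edge-preserving map $\rho_e:X^*\to X$. There are substitutions $e_i$, $i\in I$, with the following property: if a vertex $\xi$ of $X^*$ is represented by $(\xi_i)_{i\in I}$, then $\rho_{e_i}(\xi)=\xi_i$ for almost all $i$.
\end{lemma}

\begin{proof}
The groups of orthogonal domains commute, and $G_D$ fixes $v$ for $D\in\D_v$. So $\rho_e$ is well defined by Theorem \ref{vertices}. By the same theorem, every edge of $X^*$ has the form $([w]v,[w]v')$ for an edge $(v,v')$ of $X$. Its image $(e(w)v,e(w)v')$ is an edge.

For each basic letter $(D,t)$ choose a family $(t_i)$ in $G_D$ representing $t$, and put $e_i(D,t)=t_i$. Then $[w]v$ is represented by $(e_i(w)v)_{i\in I}$, and two representatives of a vertex agree for almost all $i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Let $I$ be the set of finite subsets of $Y$ containing $F$. If the theorem fails, then each $i\in I$ has an edge-preserving map $f_i:i\to X$ whose restriction to $F$ has no edge-preserving extension to $Y$. Choose an ultrafilter on $I$ containing $\{i:y\in i\}$ for every vertex $y$ of $Y$. The maps $f_i$ define an edge-preserving map $f:Y\to X^*$. By Lemma \ref{retract}, every $\rho_{e_i}\circ f:Y\to X$ is edge-preserving, and for almost all $i$ it agrees with $f_i$ on the finite set $F$. This is a contradiction.
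\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
The first statement is Theorem \ref{main1} with $Y=X$. For the second, let $F=Z_0$ be a seed, let $Z_j$ be its $j$-th rigid expansion, and take $j$ so large that $F'\subset Z_j$. An edge-preserving map $f:Z_j\to X$ agrees on $Z_0$ with some $h\in G$. If $h^{-1}f$ fixes a set pointwise and $v\in Z_j$ is the only common neighbor of that set, then $h^{-1}f$ fixes $v$. So $h^{-1}f$ fixes $Z_1,\dots,Z_j$ in turn. The sets $Z_j$ with $j$ large give the exhaustion.
\end{proof}

Theorem \ref{main1} is false if ``edge-preserving'' is replaced by ``preserving edges and non-edges''. Let $R$ be closed and orientable of genus at least three, and let $Y$ be its curve graph with one isolated vertex added. Every finite subset of $Y$ is isomorphic to an induced subgraph of the curve graph. But $Y$ is not, since superinjective self-maps of $\C(R)$ are induced by homeomorphisms \cite{Ir1} and hence are onto.

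The retractions also describe all maps from a finite graph $F$. A \emph{family} is specified by domains $D_1,\dots,D_m$ and, for each vertex $y$ of $F$, a vertex $v_y$ of $X$ and a word $w_y$ in variables $z_1,\dots,z_m$. It consists of the maps
\[y\longmapsto w_y(z_1,\dots,z_m)\,v_y,\qquad z_j\in G_{D_j}.\]

\begin{theorem}\label{param}
The set of edge-preserving maps from a finite graph $F$ to a geometric graph $X$ is a finite union of families.
\end{theorem}

\begin{proof}
Enumerate as $P_1,P_2,\dots$ the countably many families that consist of edge-preserving maps. If the theorem fails, choose edge-preserving maps $f_i\notin P_1\cup\dots\cup P_i$. For a nonprincipal ultrafilter on $\mathbb N$ they define $f:F\to X^*$. Write $f(y)=[w_y]v_y$ with $w_y$ basic, and regard the finitely many letters that occur as variables. The resulting family consists of the maps $\rho_e\circ f$, so it is some $P_j$. By Lemma \ref{retract} it contains $f_i$ for almost all $i$, a contradiction.
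\end{proof}

\section{Decidability of the first-order theory}

A first-order statement $\varphi$ about systems becomes a sentence in the language of $\Ax$ when each orbit condition is replaced by
\[\exists\gamma\ (x_1=\gamma v_1\wedge\dots\wedge x_k=\gamma v_k).\]
We denote this sentence by $\varphi$ too. Its truth in a model depends only on $W$, the constants from $V$, and the $\Gamma$-orbits of tuples from $V$.

\begin{lemma}\label{re}
The set $\Ax$ is recursively enumerable.
\end{lemma}

\begin{proof}
Name the elements of $G$ by words in $S$, and those of $\D$ and $V$ by such words applied to $\D_0$ and $V_0$. The sentences (T1), (T3), (T4) and (T5) are generated by explicit rules from a finite amount of data depending on $R$.

The word problem in $G$ is solvable, for instance through the outer action on $\pi_1(R)$. Equality of systems, and the relations $=$, $\le$, $\perp$ between domains, are decided by drawing the curves and arcs on a triangulation, putting them in minimal position, and inspecting the complementary regions. Finally, each $G_D$ is finitely generated, by Lemma \ref{bounded}(ii) and induction on height. Fixing generators for $D\in\D_0$ and conjugating, we enumerate the true sentences $g\in G_D$. So (T2) is recursively enumerable.
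\end{proof}

\begin{lemma}\label{complete}
A first-order statement about systems has the same truth value in all models of $\Ax$.
\end{lemma}

\begin{proof}
Take two models. If $d_D$ is bounded on $G_D$, then $T_D$ is empty in both, by (T5) and conjugation. By (T5), the compactness theorem and the L\"owenheim--Skolem theorem, we may replace each model by an elementarily equivalent countable one in which $\Gamma_D$ has infinitely many $\approx_D$-classes for every other $D$. So for each $D\in\D$ there is a bijection between the sets $T_D$ of the two models.

These bijections give a bijection $w\mapsto\bar w$ between basic words, which respects domains and swaps. By Theorem \ref{vertices}, the rule $[w]v\mapsto[\bar w]v$ is a well-defined bijection between the two sets of systems. It fixes $V$, and it carries the orbit of each tuple from $V$ onto the orbit of the same tuple. So it preserves every first-order statement about systems.
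\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
The structure $(G,\D,V)$ is a model of $\Ax$. By Lemma \ref{complete} and G\"odel's completeness theorem, $\Ax$ proves $\varphi$ if $\varphi$ is true, and proves $\neg\varphi$ if it is false. By Lemma \ref{re} we can enumerate the consequences of $\Ax$ until one of the two appears.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
Let the subcomplex have vertices $a_1,\dots,a_k$. The pairs of curves that span a simplex form finitely many orbits, and so do the pairs with intersection number zero. Hence the conditions that $a_i\mapsto x_i$ be simplicial, locally injective or superinjective are first-order. Rigidity and superrigidity say that every tuple $(x_1,\dots,x_k)$ satisfying the relevant conditions lies in the orbit of $(a_1,\dots,a_k)$. Theorem \ref{main2} decides these statements.

There are finitely many patterns of zero and nonzero intersection numbers for $k$ distinct curves. If one realization of a pattern spans a superrigid subcomplex, then all realizations lie in its orbit. So for each pattern it suffices to decide whether it is realized, find one realization by search, and test it.
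\end{proof}

Relabeling letters also gives a short proof of the following result, which is due to \cite{DKN} for orientable surfaces.

\begin{theorem}
The theory of every geometric graph $X$ is $\omega$-stable.
\end{theorem}

\begin{proof}
A nonprincipal ultrapower $X^*$ over $\mathbb N$ is $\aleph_1$-saturated. So it suffices to show that, for every countable $Z\subset X^*$, the automorphisms fixing $Z$ pointwise have countably many orbits on $X^*$. By Theorem \ref{vertices}, any permutations of the sets $T_D$ induce an automorphism. The elements of $Z$ can be written using countably many basic letters. Under the permutations that fix these letters, there are only countably many orbits of pairs $(w,v)$.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{ABG} T. Aougab, I. Biringer, J. Gaster, Determining the finite subgraphs of curve graphs, arXiv preprint (2017).
\bibitem{AL1} J. Aramayona, C. J. Leininger, Finite rigid sets in curve complexes, J. Topol. Anal. 5 (2013).
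\bibitem{AL2} J. Aramayona, C. J. Leininger, Exhausting curve complexes by finite rigid sets, Pacific J. Math. 282 (2016).
\bibitem{AK} F. Atalan, M. Korkmaz, Automorphisms of curve complexes on nonorientable surfaces, Groups Geom. Dyn. 8 (2014).
\bibitem{BMZ} A. Baudisch, A. Martin-Pizarro, M. Ziegler, A model-theoretic study of right-angled buildings, J. Eur. Math. Soc. 19 (2017).
\bibitem{B} J. Behrstock, Asymptotic geometry of the mapping class group and Teichm\"uller space, Geom. Topol. 10 (2006).
\bibitem{BCG} E. A. Bering IV, G. Conant, J. Gaster, On the complexity of finite subgraphs of the curve graph, arXiv:1609.02548.
\bibitem{BM} T. Brendle, D. Margalit, Normal subgroups of mapping class groups and the metaconjecture of Ivanov, J. Amer. Math. Soc. 32 (2019).
\bibitem{CLM} M. Clay, C. J. Leininger, J. Mangahas, The geometry of right-angled Artin subgroups of mapping class groups, Groups Geom. Dyn. 6 (2012).
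\bibitem{dP} R. de Pool, Finite rigid sets of the non-separating curve complex, arXiv preprint (2022).
\bibitem{DKN} V. Disarlo, T. Koberda, J. de la Nuez Gonz\'alez, The model theory of the curve graph, arXiv:2008.10490.
\bibitem{E} D. B. A. Epstein, Curves on 2-manifolds and isotopies, Acta Math. 115 (1966).
\bibitem{H1} J. Hern\'andez Hern\'andez, Edge-preserving maps of curve graphs, Topology Appl. 246 (2018).
\bibitem{H2} J. Hern\'andez Hern\'andez, Exhaustion of the curve graph via rigid expansions, Glasg. Math. J. 61 (2019).
\bibitem{HH} J. Hern\'andez Hern\'andez, C. E. Hidber, Exhaustion of $\C(N)$ via rigid expansions, arXiv:2603.14736.
\bibitem{HLM} J. Hern\'andez Hern\'andez, C. J. Leininger, R. Maungchang, Finite rigid subgraphs of pants graphs, Geom. Dedicata 212 (2021).
\bibitem{IK} S. Ilbira, M. Korkmaz, Finite rigid sets in curve complexes of non-orientable surfaces, Geom. Dedicata 206 (2020).
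\bibitem{Ir1} E. Irmak, Superinjective simplicial maps of complexes of curves and injective homomorphisms of subgroups of mapping class groups, Topology 43 (2004).
\bibitem{Ir2} E. Irmak, Exhausting curve complexes by finite superrigid sets on nonorientable surfaces, arXiv:1903.04926.
\bibitem{Iv} N. V. Ivanov, Automorphisms of complexes of curves and of Teichm\"uller spaces, Internat. Math. Res. Notices (1997).
\bibitem{K1} M. Korkmaz, Automorphisms of complexes of curves on punctured spheres and on punctured tori, Topology Appl. 95 (1999).
\bibitem{K2} M. Korkmaz, Mapping class groups of nonorientable surfaces, Geom. Dedicata 89 (2002).
\bibitem{L} F. Luo, Automorphisms of the complex of curves, Topology 39 (2000).
\bibitem{Ma} J. Mangahas, Uniform uniform exponential growth of subgroups of the mapping class group, Geom. Funct. Anal. 19 (2010).
\bibitem{MM} H. Masur, Y. Minsky, Geometry of the complex of curves II: Hierarchical structure, Geom. Funct. Anal. 10 (2000).
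\bibitem{MT} Z. Mohammadi Khangheshlaghi, K. Tent, On the model theory of the Farey graph, arXiv preprint (2025).
\bibitem{Sh} E. Shinkle, Finite rigid sets in arc complexes, Algebr. Geom. Topol. 20 (2020).
\bibitem{W} B. W\c{e}glorz, Equationally compact algebras I, Fund. Math. 59 (1966).
\end{thebibliography}

\end{document}
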